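\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,mathtools,amssymb,booktabs}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{question}{Question}[section]

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Un}{\mathrm{U}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Her}{Her}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\conv}{conv}

\title{On zero-free regions for lattice Yang--Mills theory\\ in the 't~Hooft regime}
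\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a finite set $\Lambda$ of edges of $\Z^d$, an integer $N\ge2$ and a complex number $\beta$, the partition function of $\SU(N)$ lattice Yang--Mills theory in 't~Hooft's scaling is
\[
\bZ(\Lambda;N,\beta):=\int_{\SU(N)^\Lambda}\exp\Big(N\beta\sum_p\re\Tr Q_p\Big)\prod_{e\in\Lambda}dU_e,
\]
where $Q_p$ is the holonomy around the plaquette $p$. We prove that it has a zero-free region depending on neither $N$ nor $\Lambda$. The region is open and contains the disk $|\beta|\le 1/(89(d-1))$ and the real interval $|\beta|<1/(16d-24)$. In particular, the radius of convergence of the strong coupling expansion stays bounded away from zero as $N\to\infty$. We prove a similar result for unitary multi-matrix integrals with complex potentials.

As applications we obtain, throughout this region, the $1/N$ expansion of Wilson loops to all orders, and an area law and a mass gap with constants independent of $N$.
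\end{abstract}

\section{Introduction}

Lattice Yang--Mills theory was introduced by Wilson~\cite{Wi74} as a model of quark confinement. Its behaviour for gauge groups of large rank has been studied since the work of 't~Hooft~\cite{tH74}, and links statistical physics with random matrices and the enumeration of surfaces.

Fix $d\ge2$ and let $\Lambda$ be a finite set of edges of $\Z^d$, each directed in the positive coordinate direction. A configuration assigns a matrix $U_e\in\SU(N)$ to each $e\in\Lambda$. For a closed walk $\gamma$ in $\Lambda$ of length $|\gamma|\ge1$, the \emph{holonomy} $Q_\gamma$ is the ordered product of the matrices along $\gamma$, where an edge traversed backwards contributes $U_e^{-1}$. The \emph{Wilson loop} is $W_\gamma:=N^{-1}\Tr Q_\gamma$. A \emph{plaquette} is a unit square with its four edges in $\Lambda$. The \emph{partition function} is
\[
\bZ(\Lambda;N,\beta):=\int e^{\beta\mathcal S}\prod_{e\in\Lambda}dU_e,
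\qquad
\mathcal S:=\frac N2\sum_p\big(\Tr Q_p+\Tr Q_p^{-1}\big),
\]
where $dU_e$ is the Haar probability measure and each plaquette is counted once. When $\bZ\ne0$ we write $\langle F\rangle:=\bZ^{-1}\int Fe^{\beta\mathcal S}\prod_e dU_e$. The \emph{'t~Hooft regime} is the one in which $\beta$ is fixed while $N$ is arbitrary.

Following Yang and Lee~\cite{YL52}, one rules out phase transitions by keeping the complex zeros of $\bZ$ away from the real axis. The zeros also determine the radius of convergence of the \emph{strong coupling expansion}, the Taylor series of $\log\bZ$ at $\beta=0$. Large $N$ calculations commonly let $N\to\infty$ in this series term by term. This raises a basic problem: does the series converge on a disk that is independent of both $N$ and $\Lambda$? To our knowledge this has remained open. Our main result gives a positive answer.

\begin{theorem}\label{thm:main}
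For each $d\ge2$ there is a connected open set $\cU_d\subset\C$, containing
\[
\Big\{\beta\in\C:|\beta|\le\frac1{89(d-1)}\Big\}
\qquad\text{and}\qquad
\Big\{\beta\in\mathbb R:|\beta|<\frac1{16d-24}\Big\},
\]
such that for all $N\ge2$, all finite $\Lambda$ and all $\beta\in\cU_d$ we have
\[
\bZ(\Lambda;N,\beta)\ne0 .
\]
\end{theorem}

\begin{rem}
The set $\cU_d$ is given explicitly in Section~\ref{sec:constants}. The theorem is stated for free boundary conditions. For tori and for fixed boundary conditions the proof works with $16d-16$ in place of $16d-24$; see Remark~\ref{rem:boundary}.
\end{rem}

\begin{rem}
Theorem~\ref{thm:unitary} gives a zero-free region independent of $N$ for integrals over any number of copies of $\Un(N)$, with any sufficiently small polynomial potential, real or complex.
\end{rem}

\begin{table}[ht]
\centering
\caption{The constants of Theorem~\ref{thm:main} in low dimensions, and the real range treated in~\cite{SZZ23}.}
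\medskip
\begin{tabular}{lccc}
\toprule
$d$&2&3&4\\
\midrule
radius of the zero-free disk&$1/89$&$1/178$&$1/267$\\
endpoint of the real interval&$1/8$&$1/24$&$1/40$\\
endpoint in~\cite{SZZ23}&$1/16$&$1/32$&$1/48$\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Related work}

Osterwalder and Seiler~\cite{OS78} proved analyticity, a mass gap and an area law at strong coupling by a cluster expansion. They treat the Boltzmann factor of a plaquette as a small perturbation of $1$. In our normalisation this asks for $|\beta|=O(N^{-2})$, so their disk shrinks to a point as $N\to\infty$.

The rigorous results in the 't~Hooft regime that we know of concern real $\beta$. Chatterjee~\cite{Ch19} identified the large $N$ limit of Wilson loops for $\mathrm{SO}(N)$ and small $\beta$, and showed that the limit is analytic. Chatterjee and Jafarov~\cite{CJ16}, and Jafarov~\cite{Ja16} for $\SU(N)$, proved the $1/N$ expansion below a threshold that may depend on the order of the expansion. Shen, Zhu and Zhu~\cite{SZZ23} used the Bakry--\'Emery criterion to prove uniqueness of the infinite volume measure and a mass gap for $\SU(N)$ when $|\beta|<1/(16(d-1))$. Cao, Nissim and Sheffield~\cite{CNS1,CNS2} proved the area law in the 't~Hooft regime. These arguments use the positivity of the measure, which is lost when $\beta$ is not real.

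The situation for matrix integrals is similar. Collins~\cite{Co03} proved that the Taylor coefficients of the free energy of a unitary matrix model converge as $N\to\infty$. For the free energy itself, Collins, Guionnet and Maurel-Segala~\cite{CGM09} proved convergence, and Guionnet and Novak~\cite{GN15} an asymptotic expansion, when the potential is small and real. For the Harish-Chandra--Itzykson--Zuber integral the complex case was conjectured in~\cite{GGN14}. Novak~\cite{No22} treats it, together with the Br\'ezin--Gross--Witten integral, using the character expansions of these two one-matrix integrals.

Our proof adapts the induction that Bencs, Davies, Patel and Regts~\cite{BDPR} used for the anti-ferromagnetic Potts model, which builds on work of Barvinok~\cite{Ba16}. One fixes an arbitrary set of spins and proves non-vanishing together with a bound on the effect of changing one fixed spin. Their argument ends each step by adding vectors that lie in a narrow cone. This is impossible here, since the phases involved are of order $N^2$. We replace it by a maximum principle on the complexified group. The operator that we use is the generator of Parisi's complex Langevin dynamics~\cite{Pa83}, and the principle that this dynamics gives correct averages if it stays in a bounded region comes from the physics literature~\cite{AJSS11}. What we supply is a confining force, proportional to $N$, that comes from the curvature of $\SU(N)$.

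\subsection{Applications to Wilson loops}

Deducing decay of correlations from a zero-free region is a classical idea~\cite{PL74}. Here it gives the following.

\begin{cor}\label{cor:decay}
For every compact $B\subset\cU_d$ there are $C>0$ and $\theta<1$, depending only on $d$ and $B$, such that the following hold for all $N\ge2$, all $\Lambda$ and all $\beta\in B$.
\begin{enumerate}[\textup{(\roman*)}]
\item If $\gamma$ is the boundary of an $R\times T$ rectangle, then $|\langle W_\gamma\rangle|\le C^{R+T}\theta^{RT}$.
\item If $\gamma$ and $\gamma'$ are at $\ell^\infty$-distance $n$, then
$|\langle W_\gamma W_{\gamma'}\rangle-\langle W_\gamma\rangle\langle W_{\gamma'}\rangle|\le C^{|\gamma|+|\gamma'|}\theta^{n}$.
\end{enumerate}
Moreover, as $\Lambda$ increases to the whole lattice, each $\langle W_{\gamma_1}\cdots W_{\gamma_k}\rangle$ converges to a holomorphic function on $\cU_d$.
\end{cor}

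For real $\beta$ and fixed $N$, statement (i) is known from~\cite{CNS2}, and (ii) is known in the range of~\cite{SZZ23}. The point of the corollary is that the constants do not depend on $N$ and that $\beta$ may be complex.

Our second application is 't~Hooft's expansion, to all orders on one domain.

\begin{cor}\label{cor:genus}
Let $\gamma_1,\dots,\gamma_k$ be closed walks in $\Lambda$. There are holomorphic functions $f_0,f_1,\dots$ on $\cU_d$, independent of $N$, such that for every $j\ge1$,
\[
\langle W_{\gamma_1}\cdots W_{\gamma_k}\rangle=\sum_{g=0}^{j-1}N^{-2g}f_g(\beta)+O(N^{-2j}).
\]
For $\beta$ in a compact set $B\subset\cU_d$, the implied constant depends only on $d$, $j$, $B$ and $\sum_i|\gamma_i|$. The same expansion holds for the infinite volume limit.
\end{cor}

The proof combines our bounds with the polynomial method of Chen, Garza-Vargas, Tropp and van Handel~\cite{CGTV}.

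\subsection*{Organisation of the paper}
Section~\ref{sec:prelim} explains the approach and proves the lemma that integrates out a single edge. Section~\ref{sec:induction} carries out the induction under a condition on $\beta$. Section~\ref{sec:constants} examines this condition and completes the proof of Theorem~\ref{thm:main}. Section~\ref{sec:unitary} treats unitary matrix integrals, and Section~\ref{sec:cor} proves the two corollaries. Section~\ref{sec:conclusion} contains some questions.

\section{Preliminaries, notation and main idea of the proofs}\label{sec:prelim}

The edges of $\Lambda$ parallel to the first coordinate axis form a forest. By gauge invariance we may therefore set their matrices equal to $I$, without changing $\bZ$ or the expectation of any product of Wilson loops. We do so until the end of Section~\ref{sec:constants}, and write $E$ for the set of remaining edges.

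The action $\mathcal S$ extends holomorphically to $\SL_N(\C)^E$. For $S\subseteq E$ and $g\in\SL_N(\C)^S$ we define the \emph{restricted partition function}
\[
\bZ^S_g:=\int e^{\beta\mathcal S(g,U)}\prod_{e\in E\setminus S}dU_e .
\]
It is holomorphic in $g$. The edges of $S$ are \emph{fixed} and the others are \emph{free}. If $\bZ^S_g\neq0$, we write $\langle\cdot\rangle^S_g$ for the corresponding normalised integral. We write $Se$ and $gx$ when the edge $e$ is additionally fixed to $x$.

Here is the idea. For a free edge $e$ we have
\[
\bZ^S_g=\int_{\SU(N)}\bZ^{Se}_{gx}\,dx .
\]
As in~\cite{BDPR}, we want to use an inductive bound on how the integrand varies with $x$ to show that the integral is not zero. The argument of the integrand may vary by order $N^2|\beta|$, so the integral can have enormous cancellation. We therefore strengthen the hypothesis by letting fixed edges take \emph{complex} values in a tube around $\SU(N)$, and we bound the logarithmic derivative on the whole tube. We show that a complex weight with this property still acts on holomorphic functions like a probability measure on the tube. This is enough to recover the derivative bound with one more free edge.

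For an $N\times N$ matrix $X$, let $\|X\|$ be its operator norm and put
\[
|X|_2:=(N^{-1}\Tr X^*X)^{1/2},\qquad \Her X:=\tfrac12(X+X^*),\qquad X^\circ:=X-N^{-1}(\Tr X)I .
\]
Fix $r>0$ and $0<\delta\le1$, and define
\[
\|X\|_\delta:=\max\{\|X\|,\ |X|_2/\delta\}.
\]
This norm is submultiplicative and invariant under multiplication by unitaries on either side. It does not increase on passing to the Hermitian part or to the diagonal. Since $|N^{-1}\Tr X|\le|X|_2$ and $|X^\circ|_2\le|X|_2$, we also have
\begin{equation}\label{eq:traceless}
\|X^\circ\|_\delta\le(1+\delta)\|X\|_\delta .
\end{equation}
Our \emph{tube} is the compact set
\[
K=K_r:=\{Ue^H: U\in\SU(N),\ H=H^*,\ \Tr H=0,\ \|H\|_\delta\le r\}\subset\SL_N(\C).
\]
Whether a matrix of $\SL_N(\C)$ lies in $K$ depends only on its singular values. The tube is connected, closed under inversion and contains $\SU(N)$ in its interior. Each $g\in K$ has $\|g\|\le e^r$.

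For a holomorphic function $\psi$ and a traceless matrix $X$, put $X\psi(g):=\frac d{dt}\psi(ge^{tX})|_{t=0}$. Let $\nabla\psi(g)$ be the traceless matrix with $X\psi=\Tr(X\nabla\psi)$ for all such $X$. Let $(X_a)$ be an orthonormal basis of $\mathfrak{su}(N)$ for the form $-\Tr XY$, and let $\Delta:=\sum_aX_a^2$. On holomorphic functions, $\Delta$ can be computed in any basis of $\mathfrak{sl}_N(\C)$ that is orthonormal for this bilinear form. It commutes with left and right translations.

We call a holomorphic function $\omega$ on $\SL_N(\C)$ \emph{tame} if it has no zero in $K$ and
\begin{equation}\label{eq:tame}
\big\|\Her(\nabla\omega/\omega)\big\|_\delta<\frac N2\tanh r\qquad\text{on }K .
\end{equation}
The Hermitian part of $\nabla\omega/\omega$ is the rate of change of $\arg\omega$ in the directions of $\mathfrak{su}(N)$, so \eqref{eq:tame} is a condition on angles. For tame $\omega$ we define
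\[
\cL\psi:=\Delta\psi+\sum_a\frac{X_a\omega}{\omega}X_a\psi=\Delta\psi-\frac{\Tr(\nabla\omega\,\nabla\psi)}{\omega}.
\]

\begin{lemma}\label{lem:max}
Let $\omega$ be tame, and let $\psi$ be holomorphic and non-constant on a connected neighbourhood of $K$. If $g$ maximises $\re\psi$ over $K$, then $\re\cL\psi(g)<0$.
\end{lemma}

\begin{proof}
We may translate both $\psi$ and $\omega$ on the left and right by elements of $\SU(N)$, since this preserves $K$ and \eqref{eq:tame}. So assume that $g=e^h$ with $h$ real, diagonal and traceless. We identify diagonal matrices with vectors, and write $p\cdot h=\sum_ip_ih_i$.

\emph{First derivatives.} Let $P:=\nabla\psi(g)$. For $X\in\mathfrak{su}(N)$, the curves $ge^{tX}$ and $e^{tX}g$ stay in $K$. Hence $\re\Tr(XP)=\re\Tr(XgPg^{-1})=0$ for all such $X$, so both $P$ and $gPg^{-1}$ are Hermitian. It follows that $P$ commutes with $g^2$, and so with $g$. After conjugating by an element of $\SU(N)$ that commutes with $g$, we may assume that $P$ is a real diagonal matrix $p$.

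If $h'$ is real, diagonal and traceless with $\|h'\|_\delta\le r$, then $e^{h+t(h'-h)}\in K$ for $0\le t\le1$. Differentiating at $t=0$ gives
\begin{equation}\label{eq:normal}
p\cdot h'\le p\cdot h .
\end{equation}
Taking for $h'$ the vector $h$ with two coordinates exchanged, we obtain
\begin{equation}\label{eq:ordered}
(p_i-p_j)(h_i-h_j)\ge0\qquad\text{for all }i,j.
\end{equation}

We claim that $p\cdot h>0$. By \eqref{eq:normal} with $h'=0$, the alternative is $p\cdot h=0$. Consider $u(\zeta):=\psi(e^{\zeta h})$. The strip $|\re\zeta|\le1$ is mapped into $K$ by $\zeta\mapsto e^{\zeta h}$, so $\re u$ attains its maximum over the strip at $\zeta=1$. Also $u'(1)=p\cdot h=0$. If $u$ were not constant, then $u(\zeta)-u(1)\sim c(\zeta-1)^m$ near $1$ with $c\ne0$ and $m\ge2$, and this has positive real part at points of the strip near $1$. So $u$ is constant. Then $\re\psi$ has a local maximum at $I$, which forces $\psi$ to be constant. This proves the claim.

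\emph{Second derivatives.} The matrices $g^{-1/2}X_ag^{1/2}$ form an orthonormal basis of $\mathfrak{sl}_N(\C)$. Therefore
\[
\re\Delta\psi(g)=\sum_aq(X_a),\qquad\text{where}\quad q(X):=\frac{d^2}{dt^2}\re\psi\big(g^{1/2}e^{tX}g^{1/2}\big)\Big|_{t=0}.
\]
Choose the basis to consist of diagonal matrices and of the matrices $X/\sqrt2$, where $X=cE_{ij}-\bar cE_{ji}$ with $i<j$ and $c\in\{1,\sqrt{-1}\}$. For a diagonal basis element the curve stays in $K$, so its contribution is at most $0$.

Now let $X=cE_{ij}-\bar cE_{ji}$ and $\alpha:=h_i-h_j$. For small real $t$ define $\alpha(t)$ by
\[
\sinh(\alpha(t)/2)\cos t=\sinh(\alpha/2),
\]
so that $\alpha(t)=\alpha+t^2\tanh(\alpha/2)+O(t^4)$. Put
\[
h(t):=h+\tfrac12(\alpha(t)-\alpha)(E_{ii}-E_{jj}),\qquad g(t):=e^{h(t)/2}e^{tX}e^{h(t)/2}.
\]
The matrix $g(t)$ differs from $g$ only in the block with indices $i,j$, which equals
\[
e^{(h_i+h_j)/2}\begin{pmatrix}e^{\alpha(t)/2}\cos t&c\sin t\\-\bar c\sin t&e^{-\alpha(t)/2}\cos t\end{pmatrix}.
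\]
The matrix in parentheses has determinant $1$, and the squared moduli of its entries sum to
\[
2+4\sinh^2(\alpha(t)/2)\cos^2t=2\cosh\alpha .
\]
So $g(t)$ has the same singular values as $g$, and lies in $K$. Moreover,
\[
\re\psi(g(t))=\re\psi\big(g^{1/2}e^{tX}g^{1/2}\big)+\tfrac12t^2(p_i-p_j)\tanh(\alpha/2)+O(t^3).
\]
The left side is maximal at $t=0$, so $q(X)\le-(p_i-p_j)\tanh(\alpha/2)$. As $q(X/\sqrt2)=q(X)/2$ and there are two values of $c$, we obtain
\[
\re\Delta\psi(g)\le-\sum_{i<j}(p_i-p_j)\tanh\frac{h_i-h_j}2 .
\]
For $0<|x|\le2r$ we have $\tanh(x/2)/x\ge\tanh(r)/(2r)$. Using \eqref{eq:ordered} and $\sum_ih_i=0$, this gives
\begin{equation}\label{eq:restoring}
\re\Delta\psi(g)\le-\frac{\tanh r}{2r}\sum_{i<j}(p_i-p_j)(h_i-h_j)=-\frac{N\tanh r}{2r}\,p\cdot h .
\end{equation}

\emph{The first order term of $\cL$.} Let $m$ be the diagonal of $\Her(\nabla\omega/\omega)$ at $g$. It is real and traceless, and $\|m\|_\delta<\frac N2\tanh r$. By \eqref{eq:normal} and the claim,
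\[
-\re\frac{\Tr(\nabla\omega\,\nabla\psi)}{\omega}(g)=-m\cdot p\le\frac{\|m\|_\delta}r\,p\cdot h<\frac{N\tanh r}{2r}\,p\cdot h .
\]
Adding this to \eqref{eq:restoring} finishes the proof.
\end{proof}

The next lemma takes the place of the cone lemma in~\cite{Ba16,BDPR}.

\begin{lemma}\label{lem:one}
Let $\omega$ be tame. Then $\int_{\SU(N)}\omega\,dx\ne0$. If $F$ is a holomorphic map from a neighbourhood of $K$ to a finite-dimensional complex vector space, then
\[
\frac{\int_{\SU(N)}F\omega\,dx}{\int_{\SU(N)}\omega\,dx}\in\conv F(K).
\]
\end{lemma}

\begin{proof}
Choose $r'>r$ so that $F$ is holomorphic and $\omega$ is non-zero on a neighbourhood of $K_{r'}$. Let $\Omega$ be the interior of $K_{r'}$; it is connected. Let $\cH$ be the Hilbert space of holomorphic functions on $\Omega$ that are square integrable for the Haar measure of $\SL_N(\C)$. Convergence in $\cH$ implies locally uniform convergence of all derivatives.

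The group $\SU(N)$ acts unitarily on $\cH$ by right translation, so $\cH=\bigoplus_\lambda\cH_\lambda$ is the orthogonal sum of its isotypic components. A function in $\cH$ is determined by its restriction to $\SU(N)$. Hence $\cH_\lambda$ is the finite-dimensional space of matrix coefficients of the irreducible representation $\lambda$, extended holomorphically. The operator $\Delta$ acts on $\cH_\lambda$ as a scalar $-c_\lambda\le0$, and $c_\lambda\to\infty$. Each $X_a$ preserves $\cH_\lambda$ and is skew-adjoint there, so it has norm at most $\sqrt{c_\lambda}$ on $\cH_\lambda$.

It follows that $(1-\Delta)^{-1}$ and each $X_a(1-\Delta)^{-1}$ are compact operators on $\cH$. Multiplication by $X_a\omega/\omega$ is bounded. Thus $\cL(1-\Delta)^{-1}$ is $-1$ plus a compact operator, and $\cL$ is a Fredholm operator of index $0$ from the domain of $\Delta$ to $\cH$. By Lemma~\ref{lem:max} its kernel consists of the constants. So its range has codimension $1$.

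The functional $\mu(f):=\int_{\SU(N)}f\omega\,dx$ on $\cH$ is non-zero, because matrix coefficients are dense in the continuous functions on $\SU(N)$. It vanishes on the range of $\cL$, since $\omega\cL\psi=\sum_aX_a(\omega X_a\psi)$. Hence the range of $\cL$ is exactly $\ker\mu$.

By Lemma~\ref{lem:max}, for each $\psi$ there is a point of $K$ at which $\re\cL\psi\le0$; this is trivial if $\psi$ is constant. We conclude that
\begin{equation}\label{eq:sign}
\min_K\re f\le0\qquad\text{for every }f\in\ker\mu .
\end{equation}
In particular $1\notin\ker\mu$, which is the first assertion. For a complex linear functional $\ell$, apply \eqref{eq:sign} to $f=\mu(\ell\circ F)/\mu(1)-\ell\circ F$. This gives
\[
\re\ell\big(\mu(F)/\mu(1)\big)\le\max_K\re\ell\circ F .
\]
Since $\conv F(K)$ is compact and $\ell$ is arbitrary, the second assertion follows.
\end{proof}

\section{An induction for Theorem~\ref{thm:main}}\label{sec:induction}

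For a fixed edge $e$ we write $\nabla_e$ for the gradient in the matrix assigned to $e$.

\begin{theorem}\label{thm:induction}
Let $r>0$, $0<\delta\le1$ and $\beta\in\C$ satisfy
\begin{equation}\label{eq:condition}
(1+\delta)\Big((2d-3)(e^{4r}-1)|\beta|+\frac{2(d-1)}\delta|\im\beta|\Big)<\frac12\tanh r .
\end{equation}
Then for every $N\ge2$, every $\Lambda$, every $S\subseteq E$ and every $g\in K^S$ the following statements hold.
\begin{enumerate}[label=\textup{\textbf{\Alph*}}]
\item $\bZ^S_g\ne0$.
\item For every holomorphic map $F$ from $\SL_N(\C)^E$ to a finite-dimensional complex vector space, $\langle F\rangle^S_g\in\conv F(K^E)$.
\item For every $e\in S$,
\[
\big\|\Her\big(\nabla_e\bZ^S_g/\bZ^S_g\big)\big\|_\delta<\frac N2\tanh r .
\]
\end{enumerate}
\end{theorem}

\subsection{Proof}
We use induction on the number of free edges. If there are none, then $\bZ^S_g=e^{\beta\mathcal S(g)}$ and $\langle F\rangle^S_g=F(g)$, so \textbf A and \textbf B hold. The proof of \textbf C below uses only \textbf A and \textbf B for the same set $S$, so it also covers this case.

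Suppose now that there is a free edge $e$, and that all three statements hold whenever there are fewer free edges.

\subsubsection{Proof of A}
Put $\omega(x):=\bZ^{Se}_{gx}$. By \textbf A and \textbf C for the set $Se$, the function $\omega$ is tame. Lemma~\ref{lem:one} gives $\bZ^S_g=\int_{\SU(N)}\omega\,dx\ne0$.

\subsubsection{Proof of B}
The map $\widetilde F(x):=\langle F\rangle^{Se}_{gx}$ is holomorphic wherever $\omega\ne0$, and hence on a neighbourhood of $K$. By \textbf B for the set $Se$, it maps $K$ into $\conv F(K^E)$. By Fubini's theorem and Lemma~\ref{lem:one},
\[
\langle F\rangle^S_g=\frac{\int\widetilde F\omega\,dx}{\int\omega\,dx}\in\conv\widetilde F(K)\subseteq\conv F(K^E).
\]

\subsubsection{Proof of C}
Now let $e$ denote an edge of $S$. We treat the plaquettes containing $e$ one at a time. Traverse each such plaquette $p$ so that $e$ is its last edge and is crossed in the positive direction; this does not change $\mathcal S$. Replacing $g_e$ by $g_ee^{tX}$ then replaces $Q_p$ by $Q_pe^{tX}$. Differentiating under the integral gives
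\begin{equation}\label{eq:gradient}
\frac{\nabla_e\bZ^S_g}{\bZ^S_g}=N\sum_{p\ni e}\Big(\beta\,\Big\langle\frac{Q_p-Q_p^{-1}}2\Big\rangle^S_g\Big)^\circ .
\end{equation}

Let $k_p$ be the number of edges of $p$ that lie in $E$. At any point of $K^E$, moving the unitary factors to the left gives
\[
Q_p=Ve^{H_1}\cdots e^{H_{k_p}},
\]
with $V$ unitary and $\|H_i\|_\delta\le r$ for each $i$. Expanding the exponentials, we find
\[
\|Q_p-V\|_\delta\le e^{k_pr}-1,\qquad\|Q_p^{-1}-V^*\|_\delta\le e^{k_pr}-1 .
\]
The matrix $(V-V^*)/2$ is skew-Hermitian, and its $\|\cdot\|_\delta$-norm is at most $1/\delta$. So only the imaginary part of $\beta$ contributes to $\Her(\beta(V-V^*)/2)$, and on $K^E$ we have
\[
\Big\|\Her\Big(\beta\,\frac{Q_p-Q_p^{-1}}2\Big)\Big\|_\delta\le(e^{k_pr}-1)|\beta|+\frac{|\im\beta|}\delta .
\]
The left side is a convex function of the matrix $(Q_p-Q_p^{-1})/2$. By \textbf B, the same bound therefore holds with this matrix replaced by its expectation.

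The edge $e$ lies in at most two plaquettes that involve the first coordinate direction, and these have $k_p=2$. It lies in at most $2(d-2)$ others, which have $k_p=4$. Since $2(e^{2r}-1)\le e^{4r}-1$,
\[
\sum_{p\ni e}(e^{k_pr}-1)\le(2d-3)(e^{4r}-1).
\]
By \eqref{eq:gradient} and \eqref{eq:traceless}, the norm in \textbf C is at most $N$ times the left side of \eqref{eq:condition}. This proves \textbf C and completes the induction.\qed

\section{Finding constants for Theorem~\ref{thm:main}}\label{sec:constants}

Let $\cD(r,\delta)$ be the set of $\beta\in\C$ satisfying \eqref{eq:condition}. It is bounded, open and convex, and it contains $0$. Define
\[
\cU_d:=\bigcup_{r>0,\ 0<\delta\le1}\cD(r,\delta).
\]
This set is open and connected. Statement \textbf A with $S=\emptyset$ shows that $\bZ$ has no zero in it. So Theorem~\ref{thm:main} follows from the next proposition.

\begin{proposition}
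The set $\cU_d$ contains every complex $\beta$ with $|\beta|\le1/(89(d-1))$ and every real $\beta$ with $|\beta|<1/(16d-24)$.
\end{proposition}

\begin{proof}
For the disk take $r=1/4$ and $\delta=1$. The left side of \eqref{eq:condition} is at most
\[
4\exp(1)(d-1)|\beta|\le\frac{4\exp(1)}{89}<0.1222,
\]
whereas $\frac12\tanh\frac14>0.1224$.

For real $\beta$, divide \eqref{eq:condition} by $r$ and let $r$ and $\delta$ tend to $0$. The two sides tend to $4(2d-3)|\beta|$ and $1/2$. So the condition holds for small $r$ and $\delta$ whenever $|\beta|<1/(16d-24)$.
\end{proof}

\begin{rem}\label{rem:boundary}
If we do not fix a gauge, then each edge lies in at most $2d-2$ plaquettes, each with $k_p\le4$. Theorem~\ref{thm:induction} then holds with $2d-2$ in place of $2d-3$. In this form it applies to tori, and to any boundary condition with values in $\SU(N)$. The disk is unchanged, and the interval becomes $|\beta|<1/(16(d-1))$, which is exactly the range of~\cite{SZZ23}.
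\end{rem}

\section{Unitary matrix integrals with complex potentials}\label{sec:unitary}

The group $\Un(N)$ has a flat direction, along which Lemma~\ref{lem:max} provides no confinement. We handle that direction by the cone argument of~\cite{Ba16,BDPR}.

In this section $E$ is any finite set. A \emph{word} $w$ is a product of letters $U_e^{\pm1}$ with $e\in E$, and of constant $N\times N$ matrices of operator norm at most $1$. Let $n_e(w)$ be the number of letters $U_e^{\pm1}$ in $w$, and let $|w|:=\sum_en_e(w)$.

\begin{theorem}\label{thm:unitary}
Let $N\ge1$, and let finitely many words $w$ be given with coefficients $\beta_w\in\C$ such that
\begin{equation}\label{eq:unitary}
\sum_w|\beta_w|\,n_e(w)\,2^{|w|}\le\frac1{17}\qquad\text{for every }e\in E .
\end{equation}
Then
\[
\bZ:=\int_{\Un(N)^E}\exp\Big(N\sum_w\beta_w\Tr w\Big)\prod_edU_e\ne0,
\]
and $\|\langle v\rangle\|\le2^{|v|}$ for every word $v$.
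\end{theorem}

\begin{proof}
Take $r=1/4$ and $\delta=1$, and put
\[
K':=\{e^zx:|\re z|\le1/4,\ x\in K\}.
\]
Every $g\in K'$ has $\|g^{\pm1}\|\le e^{1/2}$. Let $\kappa:=1/\cos(1/2)$, so that $\kappa e^{1/2}<2$. Define restricted partition functions as before. Let $\widehat\nabla$ be defined like $\nabla$, but using all matrices $X$ rather than only the traceless ones.

We prove the following by induction on the number of free variables, for all coefficients satisfying \eqref{eq:unitary} and all $g\in(K')^S$.
\begin{enumerate}[label=\textup{\textbf{\Alph*$'$}}]
\item $\bZ^S_g\ne0$.
\item If a holomorphic matrix-valued function $F$ on $\mathrm{GL}_N(\C)^E$ depends on at most $k$ free variables, then $\|\langle F\rangle^S_g\|\le\kappa^k\max_{(K')^E}\|F\|$.
\item $\|\widehat\nabla_e\bZ^S_g/\bZ^S_g\|\le N/17$ for every $e\in S$.
\end{enumerate}
Statement \textbf B$'$ gives $\|\langle v\rangle^S_g\|\le2^{|v|}$ for every word $v$. Since $\widehat\nabla_e\Tr w$ is a signed sum of $n_e(w)$ cyclic shifts of $w$, statement \textbf C$'$ follows from \textbf A$'$, \textbf B$'$ and \eqref{eq:unitary}. With no free variables, \textbf A$'$ and \textbf B$'$ are trivial.

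Let $e$ be any free variable, and put
\[
\omega(x):=\bZ^{Se}_{gx},\qquad y(z):=\int_{\SU(N)}\omega(e^zx)\,dx .
\]
Then $\bZ^S_g$ is the mean of $y$ over the segment from $0$ to $2\pi i$. For $|\re z|\le1/4$ the function $x\mapsto\omega(e^zx)$ is tame, by induction, \eqref{eq:traceless} and the inequality $\frac2{17}<\frac12\tanh\frac14$. Apply Lemma~\ref{lem:one}, which is trivial if $N=1$, to the function $\Tr(\widehat\nabla\omega/\omega)$. On this strip we obtain
\[
y(z)\ne0,\qquad|y'(z)/y(z)|\le N^2/17 .
\]

The function $y$ has period $2\pi i/N$. Its winding number about $0$ over a period is zero. Indeed, multiplying all $\beta_w$ by $t\in[0,1]$ preserves \eqref{eq:unitary}, and so deforms $y$ to the constant $1$ through functions without zeros. Consequently
\[
\frac{y'(z)}{y(z)}=\sum_{j\ne0}c_je^{jNz},\qquad|c_j|\le\frac{N^2}{17}e^{-|j|N/4},
\]
where the bound comes from computing $c_j$ on the two boundary lines of the strip. On the imaginary axis, $\log y$ therefore differs from a constant by at most
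\[
\sum_{j\ne0}\frac{|c_j|}{|j|N}\le\frac{2N}{17(e^{N/4}-1)}\le\frac8{17}<\frac12 .
\]
So the values of $y$ on that axis lie in a cone of half-angle $1/2$. The modulus of their mean is thus at least $\kappa^{-1}$ times the mean of $|y|$. This proves \textbf A$'$.

Statement \textbf B$'$ is trivial if $F$ depends on no free variable. Otherwise choose $e$ to be one on which it depends. By induction and Lemma~\ref{lem:one}, for imaginary $z$,
\[
\Big\|\int_{\SU(N)}\langle F\rangle^{Se}_{g(e^zx)}\,\omega(e^zx)\,dx\Big\|\le|y(z)|\,\kappa^{k-1}\max_{(K')^E}\|F\| .
\]
Averaging over $z$ and dividing by $|\bZ^S_g|$ gives \textbf B$'$.
\end{proof}

\begin{rem}
Fix $E$, the form of the words, and coefficients satisfying \eqref{eq:unitary}. Suppose that the constant matrices converge in joint $*$-distribution as $N\to\infty$. Let $\bZ_N(t)$ be the integral with coefficients $t\beta_w$. By Theorem~\ref{thm:unitary}, the functions $N^{-2}\log\bZ_N(t)$ are holomorphic on $|t|<1$, vanish at $0$ and have uniformly bounded derivatives. Each of their Taylor coefficients at $0$ converges, by a theorem of Collins~\cite{Co03}. Hence the functions converge locally uniformly on $|t|<1$. This extends the convergence of the free energy in~\cite{CGM09} to complex potentials.
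\end{rem}

\section{Proofs of the corollaries}\label{sec:cor}

A compact subset of $\cU_d$ is a finite union of compact subsets of sets $\cD(r,\delta)$. So we may work in one set $\cD=\cD(r,\delta)$. Let $\varphi$ be a conformal map from the unit disk onto $\cD$ with $\varphi(0)=0$. For $\beta\in\cD$ write $\zeta:=\varphi^{-1}(\beta)$. On a compact subset of $\cD$ we have $|\zeta|\le\theta$ for some $\theta<1$ that is independent of $N$ and $\Lambda$.

Let $W:=W_{\gamma_1}\cdots W_{\gamma_k}$ and $s:=\sum_i|\gamma_i|$. By Theorem~\ref{thm:induction} with $S=\emptyset$, the function $\langle W\rangle$ is holomorphic on $\cD$ and bounded by $A:=e^{rs}$. Hence
\begin{equation}\label{eq:series}
\langle W\rangle=\sum_{m\ge0}b_m(N)\zeta^m,\qquad|b_m(N)|\le A .
\end{equation}
Let $a_m(N)$ be the coefficient of $\beta^m$ in the Taylor series of $\langle W\rangle$ at $0$. Then $b_m$ is a linear combination of $a_0,\dots,a_m$, with coefficients depending only on $\varphi$.

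We compute the $a_m$ in the original model, without gauge fixing. The number $m!\,a_m$ is the joint cumulant of $W$ and $m$ copies of $\mathcal S$ under the product Haar measure. Recall that a joint cumulant vanishes if its arguments split into two independent non-empty families.

\subsection{Proof of Corollary~\ref{cor:decay}}
For (i), the coefficient of $\beta^m$ in $\int W_\gamma e^{\beta\mathcal S}$ is a linear combination of integrals
\[
\int W_\gamma\prod_{i=1}^m\Tr Q_{p_i}^{\pm1}.
\]
Multiplying one edge matrix by $e^{2\pi i/N}$ preserves Haar measure. So such an integral vanishes unless the $1$-chain $\gamma+\sum_i\pm\partial p_i$ is zero modulo $N$. Project this relation onto the plane of the rectangle. A finitely supported $2$-chain of $\Z^2$ with coefficients in $\Z/N\Z$ is determined by its boundary. Hence each of the $RT$ unit squares of the rectangle is the projection of some $p_i$, and $m\ge RT$. Thus $\langle W_\gamma\rangle$ vanishes to order $RT$ at $\zeta=0$. The Schwarz lemma gives
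\[
|\langle W_\gamma\rangle|\le e^{2r(R+T)}\theta^{RT}.
\]

For (ii), the coefficient of $\beta^m$ in the covariance is a linear combination of joint cumulants of $W_\gamma$, $W_{\gamma'}$ and $m$ plaquette traces. These vanish unless the plaquettes connect $\gamma$ to $\gamma'$, which requires $m\ge n$. The covariance is bounded by $2e^{r(|\gamma|+|\gamma'|)}$ on $\cD$, and we apply the Schwarz lemma again.

Finally, $a_m$ involves only plaquettes within distance $m$ of the walks. So each $b_m$ is independent of $\Lambda$ once $\Lambda$ is large enough, and \eqref{eq:series} converges locally uniformly as $\Lambda$ increases.\qed

\subsection{Proof of Corollary~\ref{cor:genus}}
We use the following standard facts about independent Haar matrices in $\Un(N)$. Consider the expectation of a product of $t$ traces of words in these matrices and their inverses, of total length $L\le N$.
\begin{itemize}
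\item By the Weingarten formula~\cite{CS06}, it is a linear combination, with coefficients independent of $N$, of terms $N^a/\prod_{i=1}^b(N+c_i)$. Here $a\ge0$, $0\le b\le L$ and $|c_i|\le L$ are integers.
\item This rational function is multiplied by $(-1)^t$ when $N$ is replaced by $-N$; see~\cite{MP19}.
\end{itemize}
For $N>L$ the expectation over $\SU(N)$ is the same. Indeed, if some variable has non-zero total exponent, then both expectations vanish by invariance under the centre. Otherwise the integrand is unchanged when a variable is multiplied by a phase.

Fix $m$ and put $L:=s+4m$. Expand the cumulants $a_0,\dots,a_m$ into products of moments, in each of which every trace is used once. Each plaquette trace carries a factor $N$, and each Wilson loop a factor $N^{-1}$. It follows that for $N>L$,
\[
b_m(N)=\frac{P(1/N)}{Q(1/N)},\qquad Q(x):=\prod_{i=1}^L(1-i^2x^2)^L,
\]
where $P$ is an even Laurent polynomial whose exponents are at most $2L^2+2L\le q:=4L^2$. Since $b_m(N)$ is bounded as $N\to\infty$, in fact $P$ is a polynomial.

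We now follow the method of~\cite{CGTV}. Let $M:=2q^2$, and let $\|\cdot\|_J$ be the supremum norm on $J:=[0,1/M]$. Markov's inequality for polynomials states that
\[
\|\pi'\|_J\le2q^2M\|\pi\|_J=M^2\|\pi\|_J
\]
for every polynomial $\pi$ of degree at most $q$. By \eqref{eq:series}, $|P(1/N)|\le A$ for all $N\ge M$. Each point of $J$ is within $1/(2M^2)$ of such a point $1/N$. Therefore $\|P\|_J\le A+\frac12\|P\|_J$, and so $\|P\|_J\le2A$.

Repeated use of Markov's inequality gives $|P^{(i)}(0)|\le2AM^{2i}$. Hence $|P|\le6A$ on the complex disk of radius
\[
\rho_m:=M^{-2}=2^{-10}(s+4m)^{-8}.
\]
On this disk $|Q|\ge1/2$. By Cauchy's estimate,
\[
\frac{P(x)}{Q(x)}=\sum_{g\ge0}c_{m,g}x^{2g},\qquad|c_{m,g}|\le12A\rho_m^{-2g}.
\]
We claim that for all $N\ge2$ and $j\ge1$,
\begin{equation}\label{eq:remainder}
\Big|b_m(N)-\sum_{g<j}c_{m,g}N^{-2g}\Big|\le17A\Big(\frac2{\rho_mN}\Big)^{2j}.
\end{equation}
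Write $u:=2/(\rho_mN)$. If $u\le1$, then $N>L$, and the left side is at most
\[
12A\sum_{g\ge j}(u/2)^{2g}\le16Au^{2j}.
\]
If $u>1$, then by \eqref{eq:series} it is at most
\[
A+12A\sum_{g<j}(u/2)^{2g}\le17Au^{2j}.
\]
This proves \eqref{eq:remainder}.

Since $\rho_m^{-1}$ grows polynomially in $m$, the series $f_g:=\sum_mc_{m,g}\zeta^m$ defines a holomorphic function on $\cD$. Multiplying \eqref{eq:remainder} by $|\zeta|^m\le\theta^m$ and summing over $m$ gives the expansion, with a constant independent of $\Lambda$. The coefficients of an asymptotic expansion are unique, so the functions $f_g$ obtained from different sets $\cD$ agree where they overlap. Finally, each $c_{m,g}$ is independent of $\Lambda$ once $\Lambda$ is large enough. So the expansion passes to the infinite volume limit.\qed

\section{Concluding remarks and questions}\label{sec:conclusion}

We have shown that lattice Yang--Mills theory has a zero-free region at strong coupling that is uniform in the rank and in the volume. Our constants are surely far from optimal, and the method says nothing about weak coupling or the continuum limit. Some restriction on $\beta$ is to be expected, since already for $d=2$ the large $N$ theory has the Gross--Witten transition~\cite{GW80}, at $\beta=1$ in our normalisation.

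\begin{question}
Let $\beta_d$ be the supremum of those $b$ for which some complex neighbourhood of $[0,b]$ is free of zeros for all $N$ and all $\Lambda$. Is $\beta_2=1$? For $d\ge3$, is $\beta_d$ the location of the first phase transition of the large $N$ theory?
\end{question}

The two-sided invariance of the tube and a computation in $2\times2$ blocks are the main ingredients of Lemma~\ref{lem:max}. Both have analogues for every compact simple group, with the pairs $i<j$ replaced by the positive roots. We expect our results to extend to the orthogonal and symplectic groups in this way, but we have not carried this out.

The proof of Corollary~\ref{cor:genus} bounds $f_g$ by a quantity of order $C^g(16g)!$. Counts of surfaces suggest much slower growth.

\begin{question}
Is $|f_g(\beta)|\le C^{g+1}(2g)!$ for small $\beta$, and is the $1/N$ expansion Borel summable there?
\end{question}

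\end{document}
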